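\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\tr}{Tr}
\newcommand{\GL}{{\rm GL}}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
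\newcommand{\T}{\mathbb T}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\M}{\mathcal M}
\newcommand{\MF}{{\mathcal M}_n^{\rm Fr}}
\newcommand{\Oz}{\mathcal O}
\newcommand{\h}{\mathcal H}

\begin{document}

\title{Rankin--Selberg $L$-functions on character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Frobenius of a curve over a finite field has finitely many fixed points among the continuous $\ell$-adic points of a twisted $\GL_n$-character variety. They correspond to cusp forms. We calculate exactly the harmonic average over these points of the Rankin--Selberg $L$-function $L(\sigma\otimes\sigma^\vee\otimes\omega,s)$, for every rank, every genus and every unramified character $\omega$. The answer is a finite combination of abelian $L$-functions indexed by the hooks of partitions. For trivial $\omega$ it is the function that Hausel and Rodriguez-Villegas proposed as the mixed Hodge polynomial, with both of its variables free. We deduce an asymptotic formula for the first moment of twisted adjoint $L$-functions over a fixed large finite field as the genus grows, and a non-vanishing theorem at the central point.
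\end{abstract}

\tableofcontents

\section{Introduction}
\stepcounter{subsection}

Let $C$ be a smooth projective geometrically connected curve of genus $g\geq0$ over $k=\F_q$, with canonical bundle $K$ and a rational point $o$. Let $n>0$ divide $q-1$ and let $\epsilon$ be a character of $k^\times$ of order $n$. Class field theory turns $\epsilon$ into a tame character of the inertia group at $o$. Fix a prime $\ell\nmid q$ and an isomorphism $\overline\Q_\ell\cong\C$. We consider the rank $n$ $\overline\Q_\ell$-local systems $\sigma$ on $\overline C\setminus o$, where $\overline C=C\otimes\overline k$, and put
\begin{equation}\label{fix}
\MF:=\{\,\sigma \mid \text{inertia at $o$ acts by the scalar $\epsilon$, and }\Frob^*\sigma\cong\sigma\,\}/\cong .
\end{equation}
These are the Frobenius fixed points of the twisted character variety $\M_n$ of Hausel and Rodriguez-Villegas \cite{HRV}. The tangent space at $\sigma$ is $H^1(\overline C,\End\sigma)$, of dimension $d_n=n^2(2g-2)+2$. We write
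$$P_\sigma(s):=\det\big(1-s\Frob\mid H^1(\overline C,\End\sigma)\big).$$

Our aim is to find the sum
\begin{equation}\label{moment}
\sum_{\sigma\in\MF}\frac{L(\End\sigma\otimes\omega,s)}{P_\sigma(1)}
\end{equation}
for any character $\omega$ of $\Pic(C)$. All our $L$-functions are power series in $s$, so that $L(\omega,s)=\sum_{D\geq0}\omega(D)s^{\deg D}$ and the critical line is the circle $|s|=q^{-1/2}$. The weights $1/P_\sigma(1)$ are the harmonic weights of analytic number theory. They are also the local terms of the Atiyah--Bott fixed point formula, whose relevance to local systems was proposed by Frenkel and Ng\^o \cite{FN}.

The problem of counting such fixed points goes back to Drinfeld \cite{Dr} and Deligne \cite{De}. It was solved by Yu in the unramified case \cite{Yu1}; for generic tame ramification see \cite{Yu2} and \cite{DGT}. The answers are expressed through the number of Higgs bundles or of absolutely indecomposable bundles, which was found by Schiffmann \cite{Sch} and brought to closed form by Mellit \cite{Mel}. In our setting the count is the residue of \eqref{moment} at $\omega=1$, $s=1$. Sums of the type \eqref{moment} were introduced in rank $2$ over number fields by Zagier \cite{Za} and Jacquet--Zagier \cite{JZ}. In higher rank Yang \cite{Ya} obtained a coarse trace formula for them, but we know of no exact evaluation in the literature for $n>2$.

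To state the result we attach to a partition $\lambda$ the product
\begin{equation}\label{Hdef}
\h_\lambda(\omega,s):=\prod\ \omega(K)^{-l}\,s^{(1-g)(2l+1)}\,L(\omega^h,q^as^h)
\end{equation}
over its boxes, with $a$, $l$ and $h$ the arm, leg and hook lengths. Define $V_n$ by
\begin{equation}\label{Vdef}
\sum_{n\geq1}V_n(\omega,s)\,T^n:=\Log\Big(\sum_\lambda\h_\lambda(\omega,s)\,T^{|\lambda|}\Big),
\end{equation}
where $\Log$ is the plethystic logarithm of \S\ref{formal}. Each $V_n$ is a finite combination of products of abelian $L$-functions.

\begin{theorem}\label{main}
For all $g\geq0$, all $n\mid q-1$ and every character $\omega$ of $\Pic(C)$,
$$
\sum_{\sigma\in\MF}\frac{L(\End\sigma\otimes\omega,s)}{P_\sigma(1)}
=\omega(K)^{\binom n2}\,s^{(g-1)n^2}\,V_n(\omega,s).
$$
\end{theorem}

Thus a first moment on $\GL_n\times\GL_n$ is expressed, with no error term, by $L$-functions on $\GL_1$. Let $\Ad\sigma$ be the trace-free part of $\End\sigma$. For $n=2$ the theorem reads
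\begin{equation}\label{n=2}
\sum_{\sigma}\frac{L(\Ad\sigma\otimes\omega,s)}{P_\sigma(1)}
=L(\omega^2,s^2)+\omega(K)s^{2g-2}\Big(L(\omega^2,qs^2)-\frac{L(\omega,s)+L(\omega,-s)}2\Big).
\end{equation}

For trivial $\omega$ we meet a known function. Given $\beta=(\beta_1,\dots,\beta_{2g})$, define $\overline H_n(z,w;\beta)$ by
$$
\sum_{n\geq 1}\frac{\overline H_n(z,w;\beta)\,T^n}{(z^2-1)(1-w^2)}
=\Log\Big(\sum_\lambda\prod\frac{\prod_i(z^{2a+1}-\beta_iw^{2l+1})}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}\,T^{|\lambda|}\Big).
$$
For $\beta=(1,\dots,1)$ this is the function conjectured in \cite{HRV} to give the mixed Hodge polynomial of $\M_n$; the version with parameters is Mozgovoy's \cite{Moz}. Three of its one-variable specializations were identified with the $E$-polynomial \cite{HRV}, the Poincar\'e polynomial \cite{Mel} and the pure part \cite{SV}. We do not treat the cohomology of $\M_n$ here. What Theorem~\ref{main} gives is an arithmetic meaning for the whole function.

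\begin{corollary}\label{untwisted}
Let $\alpha_1,\dots,\alpha_{2g}$ be the eigenvalues of $\Frob$ on $H^1(\overline C)$. Then
$$
\sum_{\sigma\in\MF}\frac{P_\sigma(s)}{P_\sigma(1)}
=s^{d_n/2}\,\overline H_n\Big(\sqrt{qs},\frac1{\sqrt s};\frac{\alpha}{\sqrt q}\Big).
$$
\end{corollary}

In particular the symmetry of $\overline H_n$ in $z$ and $w$, which underlies the curious Poincar\'e duality of \cite{HRV}, is the functional equation of the adjoint $L$-function.

Since the formula is exact, it can be used with $q$ fixed and $g\to\infty$. Put $Z(\omega,s):=\prod_{h=2}^nL(\omega^h,s^h)$.

\begin{corollary}\label{asymptotic}
For each $n\geq2$ there is a constant $c$ with the following property. If $q\geq c$, $g\geq2$, $\omega$ is unitary and $|s|=q^{-1/2}$, then
$$
\sum_{\sigma\in\MF}\frac{L(\Ad\sigma\otimes\omega,s)}{P_\sigma(1)}
=Z(\omega,s)+\big(\omega(K)(qs^2)^{g-1}\big)^{n^2-1}Z\big(\omega^{-1},\tfrac1{qs}\big)+R
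$$
with $|R|\leq c^gq^{-(n-1)(g-1)}$. If $q$ is large enough in terms of $n$ alone, then on every such curve $L(\Ad\sigma,q^{-1/2})\neq0$ for some $\sigma\in\MF$.
\end{corollary}

The two main terms come from the partitions $(1^n)$ and $(n)$. They are the terms expected from the moment recipe of \cite{CFKRS}. Theorem~\ref{main} supplies all the secondary terms as well.

The proof has three steps. First we compute the trace of multiplication by an Eisenstein series in two ways, following the idea of \cite{Za,JZ}. The twist by $\epsilon$ removes the continuous spectrum, and \eqref{moment} becomes a count of absolutely indecomposable bundles with a section. Next we add a nilpotent endomorphism, as in \cite{Sch}, and apply Serre duality on $C\times\A^1$ repeatedly. This turns the count into a sum of Euler products. Last we evaluate the Euler factor by localizing one exponential sum in two directions. The second and third steps were suggested by Donaldson--Thomas theory. The link between sheaves with a section and the series of \cite{HRV} was predicted by Chuang, Diaconescu and Pan \cite{CDP}, and the hook product in $K$-theory is due to Monavari \cite{Mon}. The use of a potential on a non-commutative Hilbert scheme comes from \cite{BBS}, and the variation of the localizing direction from \cite{NO}.

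The paper is organized as follows. In \S\ref{prelim} we gather what we need on local systems, indecomposable sheaves, partitions, infinite products and exponential sums. In \S\ref{spectral} we relate \eqref{moment} to bundles with a section. In \S\ref{count} we count these, prove Theorem~\ref{main} and derive its consequences.

\section{Preliminaries}\label{prelim}

\subsection{Local systems}\label{locsys}

Every $\sigma\in\MF$ is irreducible. Indeed, a local subsystem of rank $r$ has a determinant with local monodromy $\epsilon^r$. A tame rank one local system on $\overline C\setminus o$ is unramified at $o$, so $n\mid r$.

Hence $\sigma$ descends to $C\setminus o$, uniquely up to twist by a character $c^{\deg}$, and different values of $c$ give non-isomorphic descents. The sheaf $\End\sigma$ does not depend on the descent and extends to a local system on $C$. It is pure of weight zero \cite{La}. By the trace formula and \cite{WII},
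\begin{equation}\label{LP}
L(\End\sigma,s)=\frac{P_\sigma(s)}{(1-s)(1-qs)},\qquad P_\sigma(1)\neq0 .
\end{equation}

We use Lafforgue's theorem \cite{La} in the following form. Irreducible rank $n$ local systems on open subsets of $C$ with determinant of finite order correspond bijectively to cuspidal representations of $\GL_n$ over $k(C)$ with central character of finite order. The bijection is compatible with the local Langlands correspondence at every place.

\subsection{Indecomposable sheaves}\label{indec}

A coherent sheaf on $C$ decomposes uniquely as $E=\bigoplus I^{\oplus m_I}$ with the $I$ indecomposable. The quotient of $\End I$ by its radical is a field $\F_{q^{e_I}}$. The quotient of $\End E$ by its radical is the product of the algebras of $m_I\times m_I$ matrices over these fields. The sheaf $I$ is {\em absolutely indecomposable} when $e_I=1$.

Write $C_m:=C\otimes\F_{q^m}$. If $e_I\mid m$, then $I$ splits on $C_m$ into $e_I$ distinct absolutely indecomposable sheaves, each with direct image $I^{\oplus m/e_I}$. Every absolutely indecomposable sheaf on $C_m$ arises in this way from exactly one $I$. Consecutive Harder--Narasimhan slopes of an indecomposable bundle differ by at most $2g-2$. So there are finitely many of each rank and degree. See \cite{Sch} for these facts.

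\begin{lemma}\label{det}
A bundle $E$ of rank $n$ is absolutely indecomposable if and only if $\epsilon\circ\det$ is trivial on $\Aut E$.
\end{lemma}

\begin{proof}
On the factor $\GL_{m_I}(\F_{q^{e_I}})$ the determinant of $E$ is the norm of the ordinary determinant, raised to the power $\rk I/e_I$. Thus $\epsilon\circ\det$ is trivial exactly when $n$ divides $\rk I/e_I$ for every summand $I$.
\end{proof}

\subsection{Partitions}\label{partitions}

The diagram of $\lambda$ is $d(\lambda):=\{u\in\Z_{\geq0}^2\mid u_1<\lambda_{u_2+1}\}$. Arms are measured along the first coordinate, so $\sum l=\sum_j(j-1)\lambda_j$. The {\em content} of $u$ is $\ct(u):=u_2-u_1$. Let
$$\mathcal D:=\{\,i-\lambda_{i+1}\mid i\geq0\,\}$$
and call the integers outside $\mathcal D$ {\em holes}. The boxes of $\lambda$ correspond to the pairs $c<c'$ with $c\in\mathcal D$ and $c'$ a hole. The hook length is $c'-c$, and the arm length is the number of holes strictly between $c$ and $c'$.

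A {\em skew plane partition} is a finitely supported function $\pi:\Z_{\geq0}^2\setminus d(\lambda)\to\Z_{\geq0}$ which is weakly decreasing in both coordinates. Let $|\pi|$ be the sum of its values. Let $\|\pi\|$ be the sum of its values at the points whose content is a hole. Put $\Phi_\lambda(Q,X):=\sum_\pi Q^{\|\pi\|}X^{|\pi|}$.

\begin{lemma}\label{skew}
We have $\Phi_\lambda=\Phi_0\prod(1-Q^aX^h)^{-1}$, with the product over the boxes of $\lambda$.
\end{lemma}

\begin{proof}
We combine the slicing argument of \cite{OR} with a hook identity of Bessenrodt \cite{Be}. The values of $\pi$ on the diagonal of content $c$ form a partition $\pi^c$. The conditions on $\pi$ say that $\pi^{c+1}$ comes from $\pi^c$ by adding a horizontal strip if $c$ is a hole, and by removing one if $c\in\mathcal D$. By the skew Cauchy identity \cite[I.5, Ex.~26]{Mc} we can move each addition past each later removal, at the cost of a geometric series. This gives
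$$
\sum_\pi\prod_cX_c^{|\pi^c|}=\prod_{c<c',\ c\notin\mathcal D,\ c'\in\mathcal D}(1-X_{c+1}\cdots X_{c'})^{-1}.
$$
Set $X_c=QX$ for holes and $X_c=X$ otherwise. The pair $(c,c')$ contributes $(1-Q^aX^h)^{-1}$, where $h=c'-c$ and $a$ counts the holes strictly between.

Fix $h$ and let $f(c)$ be the number of holes among $c,\dots,c+h-1$. It equals $h$ for $c\ll0$ and $0$ for $c\gg0$, and it changes by at most $1$ at each step. Its steps from $a+1$ down to $a$ are the pairs above with invariants $(a,h)$. Its steps from $a$ up to $a+1$ are the boxes of $\lambda$ with these invariants. For $0\leq a<h$ there is exactly one more step down than up, and the lemma follows.
\end{proof}

\subsection{Formal infinite products}\label{formal}

Let $A$ be a series in $s$ and $T$ defined for every pair $(C,\omega)$. We write $A^{(m)}$ for the series attached to $C_m$ and the composite of $\omega$ with the norm, evaluated at $s^m$ and $T^m$. For example
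\begin{equation}\label{adams}
L(\omega^h,q^as^h)^{(m)}=\prod_{\zeta^m=1}L(\omega^h,\zeta q^as^h).
\end{equation}
Put
$$\Exp(A):=\exp\sum_{m\geq1}\frac{A^{(m)}}m,\qquad \Log(B):=\sum_{m\geq1}\frac{\mu(m)}m\log B^{(m)}.$$
These operations are inverse to each other by M\"obius inversion. When $\omega=1$ and $A$ is expressed in $q,\alpha_i,s,T$, or in $z,w,\beta_i,T$, passing to $A^{(m)}$ raises every variable to the power $m$. They are then the usual plethystic operations.

For a coherent sheaf $E$ on $C$ we abbreviate
$$\eta(E):=\omega(\det E)\,s^{\chi(E)},\qquad [E]:=\eta(E)\,T^{\rk E}.$$
Both are multiplicative in short exact sequences.

\subsection{Exponential sums}\label{expsums}

Fix a non-trivial additive character $\psi$ of $k$. Let $\Gm$ act on a smooth quasi-projective $k$-variety $Y$. Let $W$ be a regular function with $W(tp)=t^dW(p)$, where $d>0$.

\begin{lemma}\label{fibre}
Let $p_0\in Y(k)$ be a fixed point, and let $\Sigma$ be the sum of $\psi(W(p))$ over the $p\in Y(k)$ with $\lim_{t\to0}tp=p_0$.
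\begin{enumerate}
\item If $p_0$ is not a critical point of $W$, then $\Sigma=0$.
\item Suppose $p_0$ is critical and no weight of $T_{p_0}Y$ lies strictly between $0$ and $d$. Then $\Sigma=q^b$, where $b$ is the number of positive weights.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{BB,He} the set of points flowing to $p_0$ is equivariantly isomorphic to the positive part of $T_{p_0}Y$. On it $W$ is a linear form in the coordinates of weight $d$, plus a polynomial in those of smaller positive weight. The linear form is $dW(p_0)$, since this differential vanishes on all other weight spaces. If it is non-zero the sum vanishes. Under the hypotheses of the second part $W$ vanishes identically on this set.
\end{proof}

\section{$L$-functions and sections of bundles}\label{spectral}

\subsection{The space of cusp forms}

Let $\mathbf A$ be the ring of adeles of $k(C)$, let $\mathbf O\subset\mathbf A$ be the integral adeles, and let $\varpi$ be a uniformizer at $o$. To $\gamma\in\GL_n(\mathbf A)$ we attach the bundle $E_\gamma$ whose sections over an open set $U$ are the row vectors $v\in k(C)^n$ with $v\gamma$ integral on $U$. Let $\mathcal A$ be the space of functions $f$ on $\GL_n(k(C))\backslash\GL_n(\mathbf A)/\varpi^\Z$ such that
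$$f(\gamma\kappa)=\epsilon(\det\kappa(o))\,f(\gamma),\qquad\kappa\in\GL_n(\mathbf O).$$
The next lemma is the mechanism behind the counts in the generic case; compare \cite{De,DGT,Yu2}.

\begin{lemma}\label{bases}
The space $\mathcal A$ is finite dimensional and has two orthogonal bases.
\begin{enumerate}
\item The first has one function supported on each absolutely indecomposable bundle of rank $n$, taken modulo twists by $\Oz(o)$.
\item The second consists of cuspidal Hecke eigenforms, $n$ for each $\sigma\in\MF$.
\end{enumerate}
\end{lemma}

\begin{proof}
The double coset of $E$ supports a non-zero element of $\mathcal A$ exactly when $\epsilon\circ\det$ is trivial on $\Aut E$. So Lemma~\ref{det} gives the first basis, which is finite by \S\ref{indec}.

Let $f_P$ be the constant term of $f\in\mathcal A$ along a standard parabolic subgroup with Levi factor $\GL_r\times\GL_{n-r}$, where $0<r<n$. For $c\in k^\times$ the element $\delta={\rm diag}(cI_r,I_{n-r})$ is rational, integral and central in the Levi factor. For an adelic point $m$ of that factor we get
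$$f_P(m)=f_P(\delta m)=f_P(m\delta)=\epsilon(c)^rf_P(m).$$
By the Iwasawa decomposition $f_P=0$, so $f$ is cuspidal.

By multiplicity one, $\mathcal A$ is now an orthogonal sum of lines. There is one for each cuspidal $\pi$ which is unramified away from $o$, has central character trivial on $\varpi$, and is at $o$ the twist of an unramified representation by a tame extension of $\epsilon$. These $\pi$ correspond to the descents of the $\sigma\in\MF$ whose determinant is trivial on $\varpi$. Twisting by $c^{\deg}$ multiplies the value of the determinant on $\varpi$ by $c^n$. So each $\sigma$ has exactly $n$ such descents.
\end{proof}

\subsection{The trace of an Eisenstein series}

Define
\begin{equation}\label{Ndef}
N_n(\omega,s):=\sum_E\frac{q^{h^0(E)}-1}{q-1}\,\eta(E)\ \in\C((s)),
\end{equation}
where $E$ runs over the absolutely indecomposable coherent sheaves of rank $n$. For $n>0$ these are bundles.

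\begin{proposition}\label{trace}
For $n>0$ dividing $q-1$ we have
$$\sum_{\sigma\in\MF}\frac{L(\End\sigma\otimes\omega,s)}{P_\sigma(1)}=\omega(K)^{\binom n2}s^{(g-1)n^2}N_n(\omega,s).$$
\end{proposition}

\begin{proof}
For small $|s|$ consider the Eisenstein series
$$\mathcal E(E):=\sum_{M\in\Pic(C)}\frac{q^{h^0(E\otimes M)}-1}{q-1}\,\eta(E\otimes M).$$
It is invariant under tensoring $E$ by line bundles, so multiplication by $\mathcal E$ is an operator on $\mathcal A$. Put $h_C=|\Pic^0(C)|$. In the first basis of Lemma~\ref{bases} the operator is diagonal, and its trace is $h_CN_n(\omega,s)$.

Let $f$ be an element of the second basis, belonging to $\sigma$. The function $\mathcal E$ is the mirabolic Eisenstein series attached to the characteristic function of $\mathbf O^n$. The Rankin--Selberg unfolding \cite[\S\S2,4]{JS} expresses $\langle\mathcal Ef,f\rangle$ as a constant times
$$\int|\mathcal W_f(\gamma)|^2\,1_{\mathbf O^n}\big((0,\dots,0,1)\gamma\big)\,\eta(E_\gamma)\,d\gamma .$$
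Here $\mathcal W_f$ is the Whittaker function, and the integral is over $\GL_n(\mathbf A)$ modulo its upper unipotent subgroup. The twist at $o$ does not affect $|\mathcal W_f|$, so the unramified local calculation applies at every place. The conductor of a global additive character is a canonical divisor. Hence the first term of the resulting Dirichlet series occurs at the bundle
$$E_0=\Oz\oplus K^{-1}\oplus\dots\oplus K^{1-n},\qquad \eta(E_0)=\omega(K)^{-\binom n2}s^{(1-g)n^2},$$
and we obtain
\begin{equation}\label{RS}
\frac{\langle\mathcal Ef,f\rangle}{\langle f,f\rangle}=c_f\,\eta(E_0)\,L(\End\sigma\otimes\omega,s)
\end{equation}
with $c_f$ independent of $\omega$ and $s$.

To find $c_f$ take $\omega=1$. By Riemann--Roch, $\mathcal E(E)$ differs by a Laurent polynomial from $h_C\sum\frac{q^m-1}{q-1}s^m$, summed over the $m\geq0$ congruent to $\chi(E)$ modulo $n$. So it is a rational function, and $(1-s)\mathcal E(E)$ takes the value $h_C/(n(1-q))$ at $s=1$, whatever $E$ is. Comparing \eqref{RS} with \eqref{LP} gives $c_f=h_C/(nP_\sigma(1))$. Now sum \eqref{RS} over the second basis and equate the two traces.
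\end{proof}

\section{Counting bundles with a section}\label{count}

In \S\ref{nested} and \S\ref{local} the point $o$ and the condition $n\mid q-1$ play no role.

\subsection{Nested subschemes}\label{nested}

Let $S=C\times\A^1$, with coordinate $y$ on $\A^1$. A coherent sheaf on $C$ with a nilpotent endomorphism is the same as a coherent sheaf on $S$ supported set-theoretically on $C\times0$. Its rank, slopes and class $[\ \cdot\ ]$ are taken on $C$. By a {\em chain} we mean a sequence $Z_1\supseteq Z_2\supseteq\cdots$ of closed subschemes of $S$ supported on $C\times0$, with $Z_j$ empty for large $j$.

\begin{proposition}\label{ladder}
In $\C((s))[[T]]$ we have
\begin{equation}\label{ladder-fmla}
\Exp\Big(\sum_{n\geq0}N_n(\omega,s)T^n\Big)=\sum_{\rm chains}\ \prod_{j\geq1}[\Oz_{Z_j}\otimes K^{1-j}].
\end{equation}
\end{proposition}

\begin{proof}
We fix $n$ and work modulo $T^{n+1}$. Let $\mathcal B$ be the class of coherent sheaves on $C$ whose Harder--Narasimhan slopes are all at least $-n|2g-2|$, torsion having slope $+\infty$. It is closed under quotients and extensions. It has finitely many members of each rank and degree, and in each rank the degrees are bounded below. By \S\ref{indec} it contains every indecomposable sheaf of rank at most $n$ with a non-zero section.

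For a coherent sheaf $M$ on $S$ put
$$\Omega(M):=\sum_G\frac{|\Hom_S(M,G)|}{|\Aut_SG|}\,[G],$$
where $G$ runs over the sheaves on $S$ supported on $C\times0$ whose underlying sheaf is in $\mathcal B$. We show that both sides of \eqref{ladder-fmla} equal $\Omega(\Oz_S)/\Omega(0)$.

We begin with the left hand side. Grouping the $G$ by their underlying sheaf gives
$$\Omega(\Oz_S)=\sum_{E\in\mathcal B}\frac{\#\{\text{nilpotent elements of }\End E\}}{|\Aut E|}\,q^{h^0(E)}\,[E],$$
and the same without $q^{h^0(E)}$ for $\Omega(0)$. The fraction depends only on the semisimple quotient of $\End E$. There are $Q^{m^2-m}$ nilpotent $m\times m$ matrices over $\F_Q$, and by Euler's identity
$$\sum_{m\geq0}\frac{Q^{m^2-m}X^m}{|\GL_m(\F_Q)|}=\exp\sum_{i\geq1}\frac{X^i}{i(Q^i-1)}.$$
Both series therefore factor over the indecomposable $I\in\mathcal B$, and
$$\log\frac{\Omega(\Oz_S)}{\Omega(0)}=\sum_I\sum_{i\geq1}\frac{q^{ih^0(I)}-1}{i\,(q^{ie_I}-1)}\,[I]^i .$$
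Put $m=ie_I$. By \S\ref{indec}, the term $(I,i)$ is the contribution to $\frac1m\big(\sum_rN_rT^r\big)^{(m)}$ of the $e_I$ summands of $I$ on $C_m$. This identifies the left hand side.

For the right hand side let $F$ and $G'$ be sheaves on $S$ supported on $C\times0$. There is a long exact sequence
$$\cdots\to\Ext^i_S(G',F)\to\Ext^i_C(G',F)\xrightarrow{[y,\,\cdot\,]}\Ext^i_C(G',F)\to\cdots .$$
It shows that the Euler form on $S$ vanishes. With Serre duality on $C$ it also shows that $\Ext^2_S(G',F)$ is dual to $\Hom_S(F\otimes K^{-1},G')$. Consequently the number of embeddings $F\hookrightarrow G$ with cokernel isomorphic to $G'$, summed over $G$ with weight $1/|\Aut_SG|$, is
$$\frac{|\Ext^1_S(G',F)|}{|\Hom_S(G',F)|\,|\Aut_SG'|}=\frac{|\Hom_S(F\otimes K^{-1},G')|}{|\Aut_SG'|}.$$
If $F$ is in $\mathcal B$, then $G$ is in $\mathcal B$ exactly when $G'$ is. So for a quotient $F\in\mathcal B$ of $M$, the maps $M\to G$ with coimage $F$ contribute
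\begin{equation}\label{step}
[F]\;\Omega(F\otimes K^{-1})
\end{equation}
to $\Omega(M)$.

Start with $M=\Oz_S$ and apply \eqref{step} repeatedly. At the $j$-th step $F=\Oz_{Z_j}\otimes K^{1-j}$ for a subscheme $Z_j\subseteq Z_{j-1}$. When $Z_j$ is empty we stop, with the factor $\Omega(0)$. On $C$ the sheaf $F$ is a quotient of a sum of copies of $K^{1-j}$. Hence it is in $\mathcal B$ if $j\leq n$, and also if $Z_j$ is finite. In the remaining case $Z_1,\dots,Z_j$ all have positive rank and $j>n$, so the term vanishes modulo $T^{n+1}$.

Finally, each non-empty finite $Z_i$ contributes a positive power of $s$. So the terms which have not stopped after $j$ steps have order at least $j-c$ in $s$, with $c$ independent of $j$. In the limit $\Omega(\Oz_S)$ is $\Omega(0)$ times the sum over chains.
\end{proof}

The ideal of $Z_j$ is $y^{\lambda_j}J_j$, where $J_j$ has finite colength and $\lambda=(\lambda_1,\lambda_2,\dots)$ is a partition. The nesting condition can be checked at each closed point of $C$ separately. This leads to the series
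$$F_\lambda(Q,X):=\sum X^{\sum_j{\rm colength}(J_j)}.$$
It is summed over the sequences of ideals $J_j\subseteq\F_Q[[x,y]]$ of finite total colength with $y^{\lambda_j}J_j\subseteq y^{\lambda_{j+1}}J_{j+1}$ for all $j\geq1$. We have $[K^{1-j}]=\omega(K)^{1-j}s^{(1-g)(2j-1)}T$. So the right hand side of \eqref{ladder-fmla} equals
\begin{equation}\label{euler}
\sum_\lambda T^{|\lambda|}\Big(\prod\omega(K)^{-l}s^{(1-g)(2l+1)}\Big)\prod_{v\in C}F_\lambda\big(q^{\deg v},\omega(v)s^{\deg v}\big).
\end{equation}

\subsection{Calculation of $F_\lambda$}\label{local}

\begin{proposition}\label{localfactor}
For every prime power $Q$ we have $F_\lambda(Q,X)=\Phi_\lambda(Q,X)$.
\end{proposition}

The proof occupies this subsection. We work over $k=\F_q$ with $q$ arbitrary, and over the affine line with coordinate $x$.

Let $r$ be the number of parts of $\lambda$. We identify a monomial in $y,z$ with its exponent in $\Z^2$. Let $I\subseteq k[y,z]$ be the ideal spanned by the monomials outside $d(\lambda)$. It is generated by $e_b=y^{\lambda_{b+1}}z^b$ for $0\leq b\leq r$. With $m_b=\lambda_b-\lambda_{b+1}$, the relations are
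$$f_b:=z\,e_{b-1}=y^{m_b}e_b,\qquad1\leq b\leq r.$$
Write $\kappa=(1,1)$. Then $f_b-\kappa$ is the last box of the $b$-th row of $\lambda$.

Fix $m\geq0$. Let $G_m$ be the number of $m$-dimensional quotient $k[x,y,z]$-modules of $I[x]$ which are graded by the degree in $z$ and on which $y$ is nilpotent. The kernel of such a quotient is $\bigoplus_j z^{j-1}y^{\lambda_j}J_j$. Therefore
\begin{equation}\label{Gm}
\sum_mG_mX^m=\prod_{v\in\A^1}F_\lambda(q^{\deg v},X^{\deg v}).
\end{equation}

We express $G_m$ as an exponential sum. Let $V=k^m$ and consider the tuples
$$x,y,z\in\End V,\qquad i_0,\dots,i_r\in V,\qquad j_1,\dots,j_r\in V^*$$
for which the $i_b$ generate $V$ under $x,y,z$. No commutation is assumed. The group $\GL(V)$ acts freely on them. The quotient $Y$ is smooth, and it is projective over the affine quotient $Y_0$ of the space of all tuples \cite{Ki}. On $Y$ we have the function
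$$W=\tr\big(x[y,z]\big)+\sum_{b=1}^rj_b\big(z\,i_{b-1}-y^{m_b}i_b\big).$$
The torus $\T=\Gm^2$ acts by
$$t\cdot(x,y,z,i_b,j_b)=(x,\,t_1y,\,t_2z,\,t^{e_b}i_b,\,t^{\kappa-f_b}j_b),$$
and $W$ has weight $\kappa$. With the convention $j_0=j_{r+1}=0$, the critical points of $W$ are given by
\begin{gather}
[y,z]=0,\qquad z\,i_{b-1}=y^{m_b}i_b,\qquad j_{b+1}z=j_by^{m_b},\label{crit1}\\
[y,x]=\sum_bi_{b-1}j_b,\qquad[z,x]=\sum_b\sum_{c+c'=m_b-1}y^ci_bj_by^{c'}.\label{crit2}
\end{gather}
The critical points with $j=0$ are exactly the quotients of $I[x]$ of dimension $m$. Call such a quotient {\em nilpotent} if $y$ and $z$ are nilpotent. The nilpotent quotients form a scheme which is proper over ${\rm Sym}^m\A^1$, where $\T$ acts trivially. So they have limits along every cocharacter of $\T$.

For a rational cocharacter $\nu$ let $Y_\nu\subseteq Y$ be the set of points having a limit along $\nu$ as $t\to0$. Let
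$$\Sigma(\alpha):=\sum_{p\in Y_{(-\alpha,1)}(k)}\psi(W(p)),\qquad0<\alpha<1,\ \alpha\in\Q .$$
Choose finitely many $\T$-homogeneous generators of $k[Y_0]$. Then $Y_\nu$ is cut out by those whose weight is negative on $\nu$. Hence $Y_{(-\alpha,1)}$ changes at only finitely many $\alpha$. Moreover, for any rational $\alpha$ and small $\varepsilon>0$,
\begin{equation}\label{perturb}
Y_{(-\alpha\pm\varepsilon,1)}=\{\,p\in Y_{(-\alpha,1)}\mid\text{the limit of $p$ lies in }Y_{(\pm1,0)}\,\}.
\end{equation}

\begin{lemma}\label{constant}
The sum $\Sigma(\alpha)$ does not depend on $\alpha$.
\end{lemma}

\begin{proof}
Let $\nu=(-\alpha,1)$ with $0<\alpha<1$, so that $W$ has positive weight. By Lemma~\ref{fibre} only the points flowing to critical fixed points contribute to the sum. In view of \eqref{perturb} it suffices to show that every $\nu$-fixed critical point is a nilpotent quotient.

At such a point $V$ is graded. The operators $x,y,z$ have degrees $0,-\alpha,1$, so $y$ and $z$ are nilpotent. The vector $i_b$ has degree $\langle\nu,e_b\rangle$, and $j_b$ is supported in degree $\langle\nu,f_b-\kappa\rangle$. It remains to prove that $j=0$.

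We claim that $j_b\circ\varphi=0$ for every $k[y,z]$-linear map $\varphi:I\to V$ which preserves degrees. We need only evaluate on the monomials $u\in I$ for which $u-(f_b-\kappa)$ is proportional to $(1,\alpha)$. Since $f_b-\kappa$ lies in $d(\lambda)$ and $u$ does not, both coordinates of this difference are positive. So $u=wf_b$ for a monomial $w$. For $b>1$ the equations \eqref{crit1} give
$$j_b\varphi(wf_b)=j_bz\,\varphi(we_{b-1})=j_{b-1}y^{m_{b-1}}\varphi(we_{b-1})=j_{b-1}\varphi(wf_{b-1}).$$
Descending to $b=1$, where $j_1z=0$, proves the claim.

By \eqref{crit1} the assignment $e_b\mapsto i_b$ defines such a map $\varphi_0$. Suppose $x^c\varphi_0$ is $k[y,z]$-linear. Its image is stable under $y$ and is killed by all the $j_b$. By \eqref{crit2} it is then killed by $[y,x]$ and $[z,x]$. So $x^{c+1}\varphi_0$ is $k[y,z]$-linear too. The sum of the images of all the $x^c\varphi_0$ is stable under $x,y,z$ and contains the $i_b$. It is therefore $V$, and $j=0$.
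\end{proof}

We now evaluate $\Sigma$ at the two ends of the interval. At a $\T$-fixed point $V=\bigoplus V_u$ is bigraded. Write $V$ also for the character $\sum\dim V_u\,t^u$, and $\overline V$ for its dual. The deformations of $x$ cancel against the Lie algebra of $\GL(V)$, so the tangent space has character
\begin{equation}\label{tangent}
(t_1+t_2)V\overline V+\sum_{b=0}^rt^{e_b}\overline V+\sum_{b=1}^rt^{\kappa-f_b}V .
\end{equation}
The same formula with $t_1=1$ holds at a point fixed by the second factor of $\T$.

\begin{lemma}\label{near0}
For small $\alpha>0$ we have $\Sigma(\alpha)=q^{m^2+rm}G_m$.
\end{lemma}

\begin{proof}
Apply \eqref{perturb} at $\alpha=0$, and Lemma~\ref{fibre} to the cocharacter $(0,1)$, for which $W$ has weight $1$. We have to sum $q^{\#\{\text{positive weights}\}}$ over the critical points which are fixed by $(0,1)$ and lie in $Y_{(-1,0)}$.

For a word $w$ in $x,y,z$, the function $j_b\,w\,i_{b'}$ on $Y_0$ has weight $u-(f_b-\kappa)$ for some $u\in I$. At a $(0,1)$-fixed point it can be non-zero only if $u$ is in the same row as $f_b-\kappa$. Its $t_1$-weight is then positive, so it vanishes on $Y_{(-1,0)}$. Hence $j=0$ at our points. The coefficients of the characteristic polynomial of $y$ vanish for the same reason. So our points are among the quotients counted by $G_m$. Conversely all of these are nilpotent, and hence lie in $Y_{(-1,0)}$.

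Let $v_c$ be the dimension of the part of $z$-degree $c$. The first term of \eqref{tangent} has $\sum_{c>c'}v_cv_{c'}+\sum_{c\geq c'}v_cv_{c'}=m^2$ positive weights. For each $b\geq1$ the other two terms have $\sum_{c<b}v_c+\sum_{c\geq b}v_c=m$, and $b=0$ contributes none.
\end{proof}

\begin{lemma}\label{near1}
For $\alpha$ close to $1$ we have
$$\Sigma(\alpha)=q^{m^2+rm}\sum_Vq^{\|V\|},\qquad\|V\|:=\sum_{\ct(u)\notin\mathcal D}\dim V_u,$$
where $V$ runs over the bigraded quotients of $I[x]$ of dimension $m$.
\end{lemma}

\begin{proof}
Let $\nu=(-1+\varepsilon,1)$ with $\varepsilon>0$ small. Its fixed points are those of $\T$. At such a point $V_u=0$ for $u\notin I$, because the $i_b$ generate $V$. So $j=0$, and the critical fixed points are the bigraded quotients of $I[x]$.

We have $\langle\nu,u\rangle=\ct(u)+\varepsilon u_1$ and $\langle\nu,\kappa\rangle=\varepsilon$. Only finitely many weights occur in the argument. Such a weight $u$ is positive when $\ct(u)>0$, or when $\ct(u)=0$ and $u_1>0$. None lies strictly between $0$ and $\varepsilon$, so Lemma~\ref{fibre} applies. Also, exactly one of $u$ and $\kappa-u$ is positive.

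Rewrite \eqref{tangent} as
$$(t_1+t_2)V\overline V+\sum_{b=1}^r\big(t^{f_b}\overline V+t^{\kappa-f_b}V\big)+\Big(\sum_{b=0}^rt^{e_b}-\sum_{b=1}^rt^{f_b}\Big)\overline V .$$
The first two terms are symmetric under $u\mapsto\kappa-u$. They have $m^2+rm$ positive weights.

Each $e_b$ and each $f_b$ is the first point of $I$ on its diagonal. So for $u\in I$ the weight $e_b-u$ is positive exactly when $\ct(e_b)>\ct(u)$, and likewise for $f_b$. We have $\ct(e_b)=b-\lambda_{b+1}$ and $\ct(f_b)=\ct(e_{b-1})+1$. Put $c=\ct(u)$. Through the last term, each dimension of $V_u$ contributes
$$\#\{0\leq b\leq r\mid b-\lambda_{b+1}>c\}-\#\{0\leq b<r\mid b-\lambda_{b+1}\geq c\}$$
positive weights. This number is $1$ if $c$ is a hole and $0$ if $c\in\mathcal D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{localfactor}]
The three lemmas give $G_m=\sum_Vq^{\|V\|}$. A bigraded quotient has $V_u=k[x]/(p_u)$, for monic polynomials $p_u$ such that $p_{u'}\mid p_u$ whenever $u'\geq u$. Their orders at a closed point of $\A^1$ form a skew plane partition. By \eqref{Gm} we obtain, for every prime power $q$,
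$$\prod_{v\in\A^1}F_\lambda(q^{\deg v},X^{\deg v})=\prod_{v\in\A^1}\Phi_\lambda(q^{\deg v},X^{\deg v}).$$
Suppose $F_\lambda$ and $\Phi_\lambda$ agree below order $X^m$ for all prime powers. The difference of the two sides in order $X^m$ is then $q$ times that of $F_\lambda(q,X)$ and $\Phi_\lambda(q,X)$. The proposition follows by induction on $m$.
\end{proof}

\begin{example}
Let $\lambda=(2)$, so that $y^2J_1\subseteq J_2\subseteq J_3\subseteq\cdots$. The sequences with colengths $(2)$, $(1,1)$, $(0,2)$ and $(0,1,1)$ number $Q+1$, $1$, $Q+1$ and $1$. Their total $2Q+4$ is the coefficient of $X^2$ in $\Phi_0/((1-X)(1-QX^2))$, since $\Phi_0=1+X+(Q+2)X^2+\cdots$.
\end{example}

\subsection{Main formula}

\begin{theorem}\label{sections}
For every $n>0$ and every $\omega$ we have $N_n(\omega,s)=V_n(\omega,s)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{localfactor} and Lemma~\ref{skew}, the Euler product in \eqref{euler} is the one for the empty partition multiplied by $\prod L(\omega^h,q^as^h)$. The former equals $\Exp(N_0)$, as we see by setting $T=0$ in \eqref{ladder-fmla}. Dividing by it we get
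\begin{equation}\label{main-fmla}
\Exp\Big(\sum_{n\geq1}N_n(\omega,s)T^n\Big)=\sum_\lambda\h_\lambda(\omega,s)\,T^{|\lambda|}.
\end{equation}
This holds over every extension of $k$, so we may apply $\Log$.
\end{proof}

Together with Proposition~\ref{trace} this proves Theorem~\ref{main}.

\subsection{Special cases}

For $n=1$ we have $V_1=s^{1-g}L(\omega,s)$, and the theorem says that $|\M_1^{\rm Fr}|=|\Pic^0(C)|$. For $n=2$ we have
$$V_2=\h_{(1,1)}+\h_{(2)}-\tfrac12\h_{(1)}^2-\tfrac12\h_{(1)}^{(2)}.$$
By \eqref{adams} each term contains the factor $L(\omega,s)$. Removing it gives \eqref{n=2}.

\begin{proof}[Proof of Corollary~\ref{untwisted}]
Put $z=\sqrt{qs}$, $w=1/\sqrt s$, $\beta_i=\alpha_i/\sqrt q$ and $X=q^as^h$. The $\beta_i$ come in inverse pairs, so
$$\frac{\prod_i(z^{2a+1}-\beta_iw^{2l+1})}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}=s^{(1-g)(2l+1)}\frac{\prod_i(1-\alpha_iX)}{(1-X)(1-qX)}.$$
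This is the factor of $\h_\lambda(1,s)$ attached to the box. Hence $\overline H_n=s^{-1}(1-s)(1-qs)V_n(1,s)$. Now use Theorem~\ref{main} and \eqref{LP}.
\end{proof}

\begin{remark}
For $g\geq1$ the constant term in Corollary~\ref{untwisted} says that the weights $1/P_\sigma(1)$ add up to $1$. At $s=1$ we get $|\MF|=\overline H_n(\sqrt q,1;\alpha/\sqrt q)$. By Proposition~\ref{trace} the only non-zero poles of $N_n(1,s)$ are $1$ and $1/q$. Riemann--Roch then shows that the number of absolutely indecomposable bundles of rank $n$ is the same in every degree, and equals $|\MF|$. For $q\equiv1\bmod n$ this recovers the formula of Schiffmann and Mellit.
\end{remark}

It is instructive to look at $g=1$. Suppose $\omega(o)=1$ and $\omega$ has order $r$. Then $L(\omega^h,X)=1$ unless $r\mid h$. By Atiyah's classification \cite{At}, the absolutely indecomposable bundles of rank $n$ and degree $d$ are indexed by $\xi\in\Pic^0(C)$, with determinant $\xi^{\gcd(n,d)}\otimes\Oz(d\,o)$. They have $d$ independent sections if $d>0$ and none if $d<0$. For $d=0$ just one of them has a section; it has $h^0=1$ and trivial determinant. So \eqref{main-fmla} becomes
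$$
\sum_\lambda T^{|\lambda|}\prod_{r\mid h}L(1,q^as^h)
=\Exp\Big(\frac T{1-T}+\frac{T^r}{1-T^r}\cdot\frac{q^r-1}{q-1}\cdot\frac{(1-\alpha_1)(1-\alpha_2)\,s^r}{(1-s^r)(1-q^rs^r)}\Big).
$$
For $r=1$ this is the genus one identity conjectured in \cite{HRV} and proved in \cite{RW,CRV}. For $r>1$ it is a modular Nekrasov--Okounkov formula of the kind proposed by Walsh and Warnaar \cite{WW}. Theorem~\ref{main} extends these identities to all genera.

\subsection{Large genus}

\begin{lemma}\label{boxes}
Consider a collection of non-empty partitions with $n\geq2$ boxes in total, other than a single row or a single column. Then $\sum\max(a,l)\leq\binom{n-1}2$.
\end{lemma}

\begin{proof}
List the boxes so that each comes after those in its arm and leg. If there are two boxes with $h=1$, list them first. They cannot both lie in one arm or in one leg. So the $i$-th box has $\max(a,l)\leq i-2$ for $i\geq2$, and the bound follows.

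Otherwise we have one rectangle with at least two rows and two columns. List its outermost $2\times2$ square first. These four boxes contribute $3=\binom32$, and the $i$-th box contributes at most $i-2$ for $i>4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{asymptotic}]
We write $c$ for various constants depending only on $n$, and take $q\geq c$. The function $V_n$ is a linear combination of products $\prod_i\h_{\lambda^i}^{(m)}$ with $m\sum|\lambda^i|=n$. The coefficients depend only on $n$. By \eqref{adams} each product is made of $n$ factors $L(\omega^h,\zeta q^as^h)$, one for each box of $m$ copies of the $\lambda^i$. One of the factors is $L(\omega,s)$, and we cancel it from both sides of Theorem~\ref{main}.

The column $(1^n)$ now contributes $Z(\omega,s)$. The row $(n)$ contributes the second main term, by the functional equation
$$L(\omega,X)=\omega(K)(qX^2)^{g-1}L\big(\omega^{-1},1/(qX)\big).$$

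We estimate the other terms on the circles $|s|=2^{\pm1}q^{-1/2}$. There each argument $X=\zeta q^as^h$ has absolute value $2^{\pm h}q^{(a-l-1)/2}$, which differs from $1$ and from $1/q$ by a factor of at least $2$. The Riemann hypothesis for curves gives
$$|L(\omega^h,X)|\leq c^g\max(1,\sqrt q\,|X|)^{2g-2}\leq c^g\,q^{(g-1)\max(0,a-l)}.$$
Including the powers of $s$, a term is at most $c^gq^{(g-1)e}$ with $e=\sum\max(a,l)-\binom n2$. By Lemma~\ref{boxes} we have $e\leq1-n$. This bounds $R$ on the two circles.

The function $R$ is holomorphic between them. Indeed the left hand side has poles only on $|s|=1$ and $|s|=1/q$. In the annulus the main terms have poles only at those $s_0$ for which $\omega_0=\omega\cdot(\sqrt q\,s_0)^{\deg}$ has trivial square, and these poles are simple. The class $K$ is a square in $\Pic(C)$ \cite{Ar}, so $\omega_0(K)=1$ and the two residues cancel. The maximum principle now gives the bound on the critical circle.

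For the last statement take $\omega=1$ and write $Z(1,v/\sqrt q)=G(v)/(1-v^2)$. At $v=1$ the main terms add up to
$$\big((n^2-1)(g-1)+1\big)G(1)-G'(1).$$
The function $G$ is a product of at most $2n(g+1)$ factors $(1-\gamma v^h)^{\pm1}$ with $|\gamma|\leq q^{-1/2}$ and $h\leq n$. For $q$ large in terms of $n$ we therefore have $|G(1)|\geq2^{-g}$ and $|G'(1)|\leq(g-1)|G(1)|$. The main terms then add up to at least $2^{-g}$ in absolute value. After enlarging $q$ once more, this exceeds the bound on $R$ for all $g\geq2$.
\end{proof}

\begin{remark}
The argument is confined to $\GL_n$, to unramified $\omega$ and to the first moment. For another reductive group it would need a substitute for the Eisenstein series of Proposition~\ref{trace}, and we do not have one.
\end{remark}

\end{document}
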